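\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\Q{\mathbf{Q}}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}

\newcommand\thmmain{There exists a closed affine $3$-manifold $M$ with the following properties.
\begin{enumerate}
\item Its linear holonomy consists of positive diagonal matrices of determinant $1$, and it preserves a lattice of $\R^3$.
\item It is incomplete, and its developing map is not a cover onto its image.
\end{enumerate}}
\newcommand\thmmarkus{For all $2\leq r<n$, there is a ray geometry of rank $r$ on $\R^n$, with parallel volume, that has a closed manifold whose developing map is not a cover onto its image. In particular the Markus conjecture is false in every dimension $n\geq 3$.}
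\newcommand\thmpseudo{For all $p,q\geq 3$, there is a closed flat pseudo-Riemannian manifold of signature $(p,q)$ that is geodesically incomplete. There is also an incomplete closed complex affine threefold with a parallel holomorphic volume form.}
\newcommand\thmeight{The double of the figure-eight knot exterior has an incomplete affine structure with parallel volume.}

\title{Incomplete closed ray affine manifolds\\ with parallel volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Alexandre, the developing map of a closed manifold with a rank one ray structure is a cover onto its image, and the manifold is complete if it has parallel volume. We show that rank one is the exact limit of these results. We construct a closed $3$-manifold with a rank two ray structure and parallel volume whose developing map is not a cover onto its image.

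This disproves the Markus conjecture in every dimension $n\geq 3$. The linear holonomy can be chosen to preserve a lattice, which gives incomplete closed flat pseudo-Riemannian manifolds of every signature $(p,q)$ with $p,q\geq 3$. We also give a second, explicit counterexample on the double of the figure-eight knot exterior.
\end{abstract}

\section{Introduction}

This paper is about \emph{ray geometries}. In such a geometry, the linear part of an affine transformation of $\R^n$ must lie in a group $KA$, where $A$ is a connected group of positive diagonal matrices and $K$ is a compact group centralizing $A$. The dimension of $A$ is the \emph{rank}.

When $A$ is the group of homotheties, Fried~\cite{Fried} proved that an incomplete closed manifold develops as a cover of the complement of a point. Alexandre~\cite{Ale} extended this to all ray geometries of rank one, with an affine subspace in place of the point, and then to nilpotent model spaces~\cite{Ale2}. He deduced that in rank one a closed manifold with parallel volume is complete.

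In higher rank, affine tori already show that the developing map need not be a cover~\cite{ST}. Those examples do not have parallel volume. With parallel volume, completeness was expected in every rank. We show that it fails in the first remaining case, rank two in dimension three.

\begin{theorem*}[\ref{thm-main}]
\thmmain
\end{theorem*}

\paragraph{Markus conjecture}
The conjecture~\cite{Markus} predicts that every closed affine manifold with parallel volume is complete. Besides rank one ray geometries, it is known for nilpotent holonomy~\cite{FGH}, for solvable holonomy of small rank~\cite{GH} and for distal holonomy~\cite{Fried2}. Carri\`ere~\cite{Carriere} proved it in discompacity one, which covers dimension two. Recently Diaf, Galiay and Hanounah~\cite{DGH2} proved it for \emph{Kleinian} manifolds (quotients of domains of $\R^n$) whose holonomy is virtually solvable, or has its linear part in a semisimple group of real rank one. Their paper surveys the other known cases and records the conjecture as open.

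\begin{corollary*}[\ref{cor-markus}]
\thmmarkus
\end{corollary*}

Parallel volume forces $r<n$, so the corollary settles every rank and dimension not covered by~\cite{Ale}. The holonomy of these examples is metabelian. The Kleinian hypothesis therefore cannot be removed from the solvable case of~\cite{DGH2}.

\paragraph{Other geometries}
Closed flat Lorentzian manifolds are complete~\cite{Carriere}, and so are closed flat Kleinian manifolds of signature $(2,2)$~\cite{DGH1}. The invariant lattice in theorem~\ref{thm-main} allows us to form torus bundles over $M$, with the following consequence.

\begin{corollary*}[\ref{cor-pseudo}]
\thmpseudo
\end{corollary*}

\paragraph{The figure-eight knot}
If the linear holonomy is not required to be diagonal, a counterexample can be written down with two matrices.

\begin{theorem*}[\ref{thm-eight}]
\thmeight
\end{theorem*}

Both constructions deform the Euclidean structure of a link exterior, add totally geodesic boundary tori, and double. This plan is modelled on the work of Ballas, Danciger and Lee~\cite{BDL}, who deform cusped hyperbolic manifolds to obtain convex projective structures on their doubles. Deformations of Euclidean cone manifolds into other geometries go back at least to Porti~\cite{Porti}.

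\paragraph{Organization of the paper}
Section~\ref{sec-2} contains the definitions and the doubling construction. In section~\ref{sec-3} we find diagonal deformations of a link exterior in the $3$-torus and prove theorem~\ref{thm-main}. Section~\ref{sec-4} gives the two corollaries and theorem~\ref{thm-eight}, whose proof is independent of section~\ref{sec-3}.

\section{Ray structures and doubling}\label{sec-2}

\begin{definition}
An \emph{affine structure} on a connected $n$-manifold $M$ is given by a morphism $\rho\colon\pi_1(M)\to\R^n\rtimes\GL_n(\R)$, the \emph{holonomy}, and a $\rho$-equivariant local diffeomorphism $D\colon\widetilde M\to\R^n$, the \emph{developing map}. It is \emph{complete} if $D$ is a diffeomorphism. It has \emph{parallel volume} if the linear part of $\rho$ lies in $\SL_n(\R)$. It is a \emph{ray structure} if this linear part lies in a group $KA$ as in the introduction.
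\end{definition}

A geodesic $c\colon[0,1)\to\widetilde M$ is \emph{incomplete} if it has no limit at $1$. We then call $\lim_{s\to1}D(c(s))$ its \emph{endpoint}. If $D$ is a cover onto its image, path lifting shows that no such endpoint belongs to $D(\widetilde M)$. In particular a complete manifold has no incomplete geodesic.

\paragraph{Euclidean link exteriors}
Let $O$ be a closed orientable Euclidean $3$-manifold or $3$-orbifold. Choose a nonempty link of closed geodesics that contains the singular locus, and let $P$ be the complement of thin open round tubes around it. Write $\Gamma=\pi_1(P)$, and let $(D_0,\rho_0)$ be the Euclidean structure of $P$.

Let $T$ be the boundary torus around a component $L$. We assume that the lines of $T$ parallel to $L$ close up after one turn. Then $\Delta=\pi_1(T)$ has a basis made of a \emph{meridian} $\mu$ and of this \emph{parallel} $\gamma$. We fix a lift $\widetilde T\to\widetilde P$, hence a morphism $\Delta\to\Gamma$. The image $D_0(\widetilde T)$ is a round cylinder, and $\rho_0(\gamma)$ is a nonzero translation along its axis.

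\begin{definition}\label{def-adm}
Let $\rho_t\colon\Gamma\to\R^3\rtimes\SL_3(\R)$, $t>0$, be morphisms that converge to $\rho_0$ when $t\to0$. The family is \emph{admissible} if, for each boundary torus and each small $t$, there are affine coordinates $(w,h)\in\R^2\times\R$ with the following properties.
\begin{enumerate}
\item When $t\to0$ they converge to orthonormal coordinates in which the axis of the cylinder is $\{w=0\}$.
\item Each $g\in\Delta$ acts by $\rho_t(g)(w,h)=(B_gw,\lambda_gh+\tau_g)$.
\item The matrix $B_\gamma$ is positive diagonal, and its diagonal entries are both $>1$ or both $<1$.
\end{enumerate}
\end{definition}

Continuity at $t>0$ is not required. The model to keep in mind is the region $\{0<|w|^2h\leq1\}$ divided by $(w,h)\mapsto(2w,h/4)$. It becomes compact if we add the circle $\{w=0,\ h>0\}$. It also becomes compact if we add instead the Hopf torus $\{w\neq0,\ h=0\}$. The second choice still makes sense when the circle is singular.

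\begin{proposition}\label{prop-double}
Let $\rho_t$ be admissible. For small $t$, the double $M$ of $P$ has an incomplete affine structure with parallel volume, whose holonomy on one copy of $P$ is $\rho_t$. Moreover, for each boundary torus there is $h_t\in\R$ such that:
\begin{enumerate}
\item $D(\widetilde M)$ contains $\{h=h_t,\ w\neq0\}$, and every point of the line $\{w=0\}$ is the endpoint of an incomplete geodesic;
\item the holonomy of $M$ lies in the group generated by $\rho_t(\Gamma)$ and the reflections $(w,h)\mapsto(w,2h_t-h)$ of the various tori.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: deforming $P$.} This is the Ehresmann--Thurston principle. Choose a smooth compactly supported function $\chi\geq0$ on $\widetilde P$ with $\sum_{g\in\Gamma}\chi(g^{-1}p)=1$, and put
\begin{equation}
D_t(p)=\sum_{g\in\Gamma}\chi(g^{-1}p)\,\rho_t(g)D_0(g^{-1}p).
\end{equation}
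This map is $\rho_t$-equivariant and converges to $D_0$ in the $C^1$ topology on compact sets. Since $P$ is compact, it is a local diffeomorphism for small $t$.

\emph{Step 2: the position of a boundary torus.} The line $\{w=0\}$ and the radial vector field $(w,0)$ are invariant under $\rho_t(\Delta)$. For small $t$, the surface $D_t(\widetilde T)$ avoids this line, and the radial field is transverse to it and points into $P$. Indeed, this holds on a compact fundamental set of $\widetilde T$ by convergence, and then everywhere by equivariance.

Let $U$ be the universal cover of $\R^2-\{0\}$, with polar coordinates $|w|>0$ and $\phi\in\R$. We lift $D_t|_{\widetilde T}$ to a map $\widehat D_t\colon\widetilde T\to U\times\R$, in such a way that $\widehat D_t\to\widehat D_0$. It is equivariant for an action of $\Delta$ on $U\times\R$ that lifts $\rho_t$, and these actions also converge. At $t=0$, a suitably oriented $\mu$ adds the cone angle $\omega>0$ to $\phi$, while $\gamma$ leaves $\phi$ unchanged. Hence for small $t$:
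\begin{itemize}
\item $\mu$ increases $\phi$ by at least $\omega/2$ everywhere;
\item $\gamma$ preserves each sector $\{l\pi/2\leq\phi\leq(l+1)\pi/2\}$, $l\in\Z$, since $B_\gamma$ is positive diagonal.
\end{itemize}

Replacing $\gamma$ by its inverse if necessary, we assume that $B_\gamma$ expands. The determinant is $1$, so $0<\lambda_\gamma<1$. Thus $\gamma$ has a unique fixed point $h_t$ on the $h$-line, and the whole abelian group $\Delta$ fixes it. We have $|h_t|\to\infty$, because $\rho_0(\gamma)$ is a nonzero translation. So $\widehat D_t(\widetilde T)$ avoids the invariant set $\{h=h_t\}$ for small $t$. We fix such a $t$, and we choose the sign of $\zeta=\pm(h-h_t)$ so that $\zeta>0$ on $\widehat D_t(\widetilde T)$. Each $g\in\Delta$ multiplies $\zeta$ by $\lambda_g>0$.

\emph{Step 3: the piece to be added.} Let $V=\{(\phi,\zeta):\zeta>0\}$ be the space of radial half-lines of $\{\zeta>0\}\subset U\times\R$. The group $\Delta$ acts properly on $U$ and on $V$. Indeed, $\mu^i\gamma^j$ moves $\phi$ by at least $|i|\omega/2-\pi/2$. If it sends a given compact set to a set that meets it, then $i$ is bounded. The coordinate $|w|$ on $U$, or $\zeta$ on $V$, then bounds $j$. Both actions are free because $\Delta$ is torsion-free. The quotients are surfaces with fundamental group $\Z^2$, so they are tori.

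Consider the affine manifold $E=(U\times\R)/\Delta$. It is an oriented line bundle over the totally geodesic torus $T_0=\{\zeta=0\}$. Hence $E_+=\{\zeta>0\}$ is identified with $T_0\times(0,\infty)$. The radial flow also makes $E_+$ a principal $\R$-bundle over $V/\Delta$.

The map $T\to V/\Delta$ induced by $\widehat D_t$ is a local diffeomorphism between tori and an isomorphism on fundamental groups. It is therefore a diffeomorphism, and $T$ embeds in $E_+$ as a section of the radial flow. A thin collar of $T$ in $P$ embeds affinely on its outer side. Let $C\subset E_+$ be its closed inner side.

Let a point move on a radial half-line with $|w|\to0$. Powers $\gamma^j$ with $j\to+\infty$ bring its $U$-coordinate back into a fixed compact set, and they multiply $\zeta$ by $\lambda_\gamma^j\to0$. So the point approaches $T_0$ in $E$. In the same way, it goes to the other end of $T_0\times(0,\infty)$ when $|w|\to\infty$. Choose $\delta$ with $T\subset T_0\times(\delta,1/\delta)$. By connectedness,
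\begin{equation}
T_0\times(0,\delta]\subset C\subset T_0\times(0,1/\delta).
\end{equation}
Thus $C\cup T_0$ is a compact manifold bounded by $T$ and $T_0$. It is a product of a torus and an interval, since an incompressible torus in $T_0\times\R$ is isotopic to a level~\cite{Wal}.

\emph{Step 4: doubling.} The reflection $\sigma\colon\zeta\mapsto-\zeta$ commutes with $\Delta$, so it acts affinely on $E$. Put $W=C\cup T_0\cup\sigma(C)$. For each boundary torus, glue $W$ to one copy of $P$ along $T$, and to a second copy along $\sigma(T)$. We obtain an affine structure on the double $M$, and it satisfies~(2). Its linear holonomy has determinant $\pm1$. Since $M$ is orientable, it has parallel volume.

In $U\times\R$, every radial half-line lies over $W$ for $|w|$ small. Followed towards $w=0$, it gives a geodesic of $M$ defined for a finite time. A limit of this geodesic would belong to the compact set $W$ and would lift to a limit in $U\times\R$, which does not exist. The geodesic is therefore incomplete. Finally $T_0$ develops onto $\{h=h_t,\ w\neq0\}$. This proves~(1).
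\end{proof}

\section{Diagonal deformations}\label{sec-3}

\paragraph{Idea of the proof of theorem~\ref{thm-main}}
A diagonal affine action on $\R^3$ is a triple of affine actions on $\R$. Once the linear parts are chosen, the translation parts solve linear equations. We use a link in the $3$-torus that is symmetric under $p\mapsto-p$. The eight fixed points of this symmetry force each space of solutions to have dimension at least $4$, for \emph{every} symmetric linear part. We then show that the limit equations at $t=0$ have a space of solutions of dimension at most $4$. So each limit solution is approached by exact ones, and it is enough to exhibit a good one. The freedom left in the linear part provides the invariant lattice.

\paragraph{The link}
Let $O=\R^3/(28\Z)^3$, with coordinates $(x,y,z)$. We use the following five vectors of $\R^5$. Note that $\sum m_i=\sum k_i=0$.
\begin{equation}
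\begin{array}{c|rrrrr}
i&1&2&3&4&5\\\hline
u_i&2&2&5&11&13\\
v_i&1&-12&3&9&12\\
m_i&-6&2&5&5&-6\\
s_i&8&0&-4&-4&8\\
k_i&12&0&-5&5&-12
\end{array}
\end{equation}
For each label $(i,\pm)$ we define an \emph{$x$-line}, a \emph{$y$-line} and a \emph{$z$-line} by the respective equations
\begin{equation}
(y,z)=\pm(u_i,v_i),\qquad (z,x)=\pm(u_i,v_i),\qquad (x,y)=\pm(u_i,v_i).
\end{equation}
These thirty circles are disjoint, because no $u_i$ equals a $|v_j|$. Let $P$ be the exterior of their tubes of radius $1/4$. It is invariant under the cyclic permutation of the coordinates and under $\iota\colon p\mapsto-p$. It contains the eight fixed points of $\iota$.

Denote by $X(y,z)$, $Y(z,x)$, $Z(x,y)$ the positively oriented circles parallel to the three axes, and by $X_0,Y_0,Z_0$ those through the origin. The parallel $\gamma_L$ of a line $L$ is such a circle. We orient the meridian $\mu_L$ by the right-hand rule. When a circle is moved across a line $L$, its homology class in $P$ changes as follows, as one sees on the annulus it sweeps out.
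\begin{equation}\label{eq-cross}
\begin{array}{c|cc}
L&\text{gains }\mu_L&\text{loses }\mu_L\\\hline
x\text{-line}&Z\text{, as $y$ increases}&Y\text{, as $z$ increases}\\
y\text{-line}&X\text{, as $z$ increases}&Z\text{, as $x$ increases}\\
z\text{-line}&Y\text{, as $x$ increases}&X\text{, as $y$ increases}
\end{array}
\end{equation}
By the exact sequence of the pair $(O,P)$, the space $H_1(P;\R)$ is generated by $X_0,Y_0,Z_0$ and the meridians. The only relations say that the ten meridians of each direction have sum zero.

\paragraph{Linear parts}
Let $\Pi$ be the group of all lifts of $\mathrm{id}$ and $\iota$ to $\widetilde P$. It contains $\Gamma$ with index $2$, and $\Hom(\Pi,\R)$ is the space of $\iota$-invariant classes in $H^1(P;\R)$.

The map $\iota$ sends $\mu_L$ to $\mu_{\iota L}$. It reverses every coordinate circle through one of its fixed points, so invariant classes vanish on these circles. An invariant class is therefore the same thing as a triple $[a,b,c]$ of vectors of $\R^5$, each with sum zero. Here $a_i$, $b_i$, $c_i$ are the values on the meridians of the $x$-, $y$- and $z$-lines $(i,\pm)$. Define
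\begin{equation}
\begin{aligned}
\alpha_1&=[0,-m,m],&\alpha_2&=[m,0,-m],&\alpha_3&=[-m,m,0],\\
\beta_1&=\tfrac17[k,-k,0],&\beta_2&=\tfrac17[0,k,-k],&\beta_3&=\tfrac17[-k,0,k].
\end{aligned}
\end{equation}
Each of the two triples has sum zero and is permuted by the cyclic symmetry. We consider any classes $\theta_l\in\Hom(\Pi,\R)$, depending on $t>0$, such that
\begin{equation}\label{eq-theta}
\theta_l=t\alpha_l+t^2\beta_l+o(t^2)\quad(l=1,2,3),\qquad\theta_1+\theta_2+\theta_3=0.
\end{equation}

To compute with these classes, put for $0\leq x\leq14$
\begin{equation}
F_u(x)=\sum_{u_j<x}m_j,\qquad G_u(x)=\sum_{u_j<x}m_j(x-u_j),\qquad S_u(x)=\sum_{u_j<x}s_j.
\end{equation}
Define $F_v,G_v,S_v$ in the same way, with $|v_j|$ in place of $u_j$. Extend $F_u,F_v$ to odd functions on $[-14,14]$, and the other four to even functions. We will need the following values.
\begin{equation}\label{eq-table}
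\begin{array}{c|rrrrr}
i&1&2&3&4&5\\\hline
F_v(u_i)&-6&-6&-1&4&0\\
F_u(v_i)&0&-6&-4&1&6\\
d_i:=-F_v(u_i)-F_u(v_i)&6&12&5&-5&-6\\\hline
G_v(u_i)&-6&-6&-14&-10&-6\\
S_u(v_i)&0&0&8&4&0\\\hline
G_u(v_i)&0&0&-4&-8&0\\
S_v(u_i)&8&8&4&0&8
\end{array}
\end{equation}
The data were chosen so that, for every $i$,
\begin{equation}\label{eq-ident}
6+G_v(u_i)+S_u(v_i)=0,\qquad 8+G_u(v_i)-S_v(u_i)=0,\qquad d_is_i=4k_i.
\end{equation}

By \eqref{eq-cross} we have $\alpha_1(Z(x,y))=F_v(x)$ and $\alpha_2(Z(x,y))=F_u(y)$. Hence the $z$-line $L$ with label $(i,\pm)$ satisfies
\begin{equation}\label{eq-rates}
(\alpha_1,\alpha_2,\alpha_3)(\gamma_L)=\pm\big(F_v(u_i),F_u(v_i),d_i\big).
\end{equation}
By cyclic symmetry, $\alpha_1(\gamma_L)$ equals $\pm F_u(v_i)$ for the $y$-line $(i,\pm)$, and $\pm d_i$ for the $x$-line $(i,\pm)$.

\begin{lemma}\label{lem-sign}
For small $t>0$, every $z$-line $L$ satisfies $\theta_1(\gamma_L)\theta_2(\gamma_L)>0$. The cyclically permuted statements hold as well.
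\end{lemma}

\begin{proof}
By invariance under $\iota$ it is enough to treat the labels $(i,+)$. For $i=2,3,4$ the claim follows from \eqref{eq-rates} and \eqref{eq-table}.

For $i=1$ we have $\gamma_L=Z_0-\mu'$, where $\mu'$ is the meridian of the $y$-line $(1,+)$. So $\theta_1(\gamma_L)\sim-6t$ and $\theta_2(\gamma_L)\sim-\frac{12}{7}t^2$.

For $i=5$ we have $\gamma_L=Z(14,14)-\mu''$, where $\mu''$ is the meridian of the $x$-line $(5,+)$. So $\theta_1(\gamma_L)\sim\frac{12}{7}t^2$ and $\theta_2(\gamma_L)\sim6t$.
\end{proof}

\paragraph{Translation parts}
We now treat the coordinate $x$, and we write $\theta,\alpha,\beta$ for $\theta_1,\alpha_1,\beta_1$. The $y$-lines and $z$-lines will be called \emph{transverse}. They all satisfy $\alpha(\mu_L)\neq0$.

Through $D_0$, the group $\Pi$ acts on the coordinate $x$ as an infinite dihedral group. Let $\varepsilon\colon\Pi\to\{\pm1\}$ be the linear part of this action and let $N$ be the kernel of the action. Then $N$ is the fundamental group of the infinite cyclic cover $\widehat P\subset\R\times(\R/28\Z)^2$ of $P$. Choose involutions $j_0,j_1\in\Pi$ that fix points above $(0,0,0)$ and $(14,0,0)\in\widehat P$ respectively. They act by $x\mapsto-x$ and $x\mapsto28-x$, and $\Pi=N\rtimes\langle j_0,j_1\rangle$.

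Let $\mathcal Z_t$ be the vector space of maps $c\colon\Pi\to\R$ such that $c(j_0)=0$ and
\begin{equation}\label{eq-action}
g\cdot x=\varepsilon(g)e^{\theta(g)}x+c(g)
\end{equation}
is an action of $\Pi$ on $\R$.

\begin{lemma}\label{lem-lower}
For every $t>0$ we have $\dim\mathcal Z_t\geq4$.
\end{lemma}

\begin{proof}
Let $\R_\theta$ be the line on which $\Pi$ acts by $\varepsilon e^\theta$. Since $\theta$ vanishes on torsion elements, every involution lifting $\iota$ acts on it by $-1$. In particular each class of $H^1(\Pi;\R_\theta)$ contains exactly one cocycle with $c(j_0)=0$. Thus $\mathcal Z_t\simeq H^1(\Pi;\R_\theta)$.

Choose an $\iota$-invariant triangulation of $P$ whose only invariant simplices are the eight fixed points. Consider the complex of $\Pi$-equivariant cochains on $\widetilde P$ with values in $\R_\theta$. Each pair of exchanged simplices contributes one dimension, and the fixed points contribute nothing. The Euler characteristic of $P$ is $0$, so that of the complex is $(0-8)/2=-4$.

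The cohomology of this complex is the $\iota$-invariant part of $H^*(P;\R_\theta)$. It is $H^1(\Pi;\R_\theta)$ in degree $1$. It vanishes in degree $3$, since $P$ has boundary. Therefore $\dim H^1(\Pi;\R_\theta)\geq4$.
\end{proof}

\paragraph{The limit equations}
The cover $\widehat P$ is the exterior of ten noncompact $x$-lines and of infinitely many transverse lines. Each transverse line $L$ has an abscissa $x_L\in\R$. The space $H_1(\widehat P;\R)$ is generated by $Y_0$, $Z_0$ and the meridians. The only relation says that the meridians of the ten $x$-lines have sum zero.

\begin{definition}
Let $\mathcal Z_0$ be the vector space of pairs $(a,\eta)\in\R\times\Hom(N,\R)$ such that
\begin{align}
&\eta(j_0gj_0)=-\eta(g),\quad\eta(j_1gj_1)=-\eta(g)-a\,\alpha(g)&&\text{for }g\in N,\label{eq-sym}\\
&\alpha(\mu_L)\,\eta(\gamma_L)=\alpha(\gamma_L)\,\eta(\mu_L)&&\text{for transverse lines }L,\label{eq-trans}\\
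&\beta(\mu_L)\,a=\alpha(\gamma_L)\,\eta(\mu_L)&&\text{for $x$-lines }L.\label{eq-axial}
\end{align}
\end{definition}

\begin{lemma}\label{lem-upper}
We have $\dim\mathcal Z_0\leq4$.
\end{lemma}

\begin{proof}
By \eqref{eq-table}, exactly two transverse lines with $0<x_L<14$ satisfy $\alpha(\gamma_L)=0$. They are the $y$-line $L'$ of abscissa $1$ and the $z$-line $L''$ of abscissa $13$. Suppose that
\begin{equation}
a=\eta(Z_0)=\eta(\mu_{L'})=\eta(\mu_{L''})=0.
\end{equation}
We show that $\eta=0$.

No $d_i$ is zero, so by \eqref{eq-axial} $\eta$ vanishes on the meridians of the $x$-lines. Equation \eqref{eq-trans} gives $\eta(\gamma_{L'})=0$. The classes $\gamma_{L'}$ and $Y_0$ differ by meridians of $x$-lines, so $\eta(Y_0)=0$.

Now take the transverse lines with $0<x_L<14$ in order of increasing abscissa. By \eqref{eq-cross}, $\gamma_L$ is a combination of $Y_0$ or $Z_0$, of meridians of $x$-lines, and of meridians of transverse lines with abscissa in $(0,x_L)$. By induction $\eta(\gamma_L)=0$. Then $\eta(\mu_L)=0$, by assumption if $L$ is $L'$ or $L''$, and by \eqref{eq-trans} otherwise. Finally \eqref{eq-sym} shows that $\eta$ vanishes on all the remaining meridians.
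\end{proof}

\begin{lemma}\label{lem-sol}
There is $(28,\eta)\in\mathcal Z_0$ such that $\eta(\mu_L)=-x_L\,\alpha(\mu_L)$ for every transverse line $L$.
\end{lemma}

\begin{proof}
Define $\eta$ on the transverse meridians by this formula. Put $\eta(\mu_L)=\pm s_i$ for the $x$-line $(i,\pm)$, and put $\eta(Y_0)=8$, $\eta(Z_0)=6$. This respects the relation in $H_1(\widehat P;\R)$.

Both equations \eqref{eq-sym} hold on the meridians, since $j_0$ and $j_1$ change the sign of the label and send $x_L$ to $-x_L$ and $28-x_L$. The equation for $j_0$ holds on $Y_0$ and $Z_0$, which $j_0$ reverses. For $j_1$, we use as generators the two parallel circles through $(14,0,0)$ instead. They are reversed by $j_1$ and $\alpha$ vanishes on them. This proves \eqref{eq-sym}.

Equation \eqref{eq-axial} reads $4k_i=d_is_i$, which is the last identity of \eqref{eq-ident}.

For coordinates in $[-14,14]$, the rules \eqref{eq-cross} give
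\begin{equation}
\begin{aligned}
(\eta+x\alpha)(Z(x,y))&=6+G_v(x)+S_u(y),\\
(\eta+x\alpha)(Y(z,x))&=8+G_u(x)-S_v(z).
\end{aligned}
\end{equation}
In the second formula we used that the only negative $v_j$ has $s_j=0$. By the first two identities of \eqref{eq-ident}, we get $\eta(\gamma_L)=-x_L\alpha(\gamma_L)$ for every transverse line with $|x_L|<14$. By \eqref{eq-sym} the same is true for all transverse lines. This implies \eqref{eq-trans}.
\end{proof}

\begin{proposition}\label{prop-line}
There are $c_t\in\mathcal Z_t$ such that, when $t\to0$, the actions \eqref{eq-action} converge to the Euclidean action of $\Pi$ on the coordinate $x$. Moreover, for each transverse line $L$ of $\widehat P$ and small $t$, the elements $\mu_L$ and $\gamma_L$ have a common fixed point, which converges to $x_L$.
\end{proposition}

\begin{proof}
Choose a finite set $\mathcal G\subset N$ that generates $\Pi$ together with $j_0$ and $j_1$. Its conjugates under $\langle j_0,j_1\rangle$ generate $N$. We embed all our spaces in $\R\times\R^{\mathcal G}$ by
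\begin{equation}
\mathcal Z_t\ni c\mapsto\big(c(j_1),\,t^{-1}c|_{\mathcal G}\big),\qquad\mathcal Z_0\ni(a,\eta)\mapsto(a,\eta|_{\mathcal G}).
\end{equation}

Suppose that elements $c\in\mathcal Z_t$ converge in $\R\times\R^{\mathcal G}$ along a sequence $t\to0$. We claim that the limit belongs to $\mathcal Z_0$. Let $a=\lim c(j_1)$. For $g,g'\in N$ and $j\in\{j_0,j_1\}$, formula \eqref{eq-action} gives
\begin{equation}
c(gg')=c(g)+e^{\theta(g)}c(g'),\qquad c(jgj)=-c(g)-(e^{\theta(g)}-1)\,c(j).
\end{equation}
So $c/t$ converges at every element of $N$, and its limit $\eta$ is a morphism satisfying \eqref{eq-sym}. Since $\mu_L$ and $\gamma_L$ commute,
\begin{equation}\label{eq-comm}
(e^{\theta(\mu_L)}-1)\,c(\gamma_L)=(e^{\theta(\gamma_L)}-1)\,c(\mu_L).
\end{equation}
Divide by $t^2$ and pass to the limit. For a transverse line we obtain \eqref{eq-trans}. For an $x$-line we have $\theta(\mu_L)=t^2\beta(\mu_L)+o(t^2)$. We also have $\gamma_L\in Nj_1j_0$, so $c(\gamma_L)\to a$. We obtain \eqref{eq-axial}, and the claim is proved.

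By lemma~\ref{lem-lower} we can choose a $4$-dimensional subspace in each $\mathcal Z_t$. Any accumulation point of these subspaces in the Grassmannian, as $t\to0$, is contained in $\mathcal Z_0$. By lemma~\ref{lem-upper} it equals $\mathcal Z_0$. The subspaces therefore converge to $\mathcal Z_0$, and there are $c_t\in\mathcal Z_t$ converging to the element $(28,\eta)$ of lemma~\ref{lem-sol}.

We have $c_t(j_1)\to28$, and $c_t(g)\to0$ for $g\in N$. So the actions converge to the Euclidean one. For a transverse line, $\mu_L$ has the unique fixed point
\begin{equation}
\frac{c_t(\mu_L)}{1-e^{\theta(\mu_L)}}\longrightarrow-\frac{\eta(\mu_L)}{\alpha(\mu_L)}=x_L.
\end{equation}
The element $\gamma_L$ commutes with $\mu_L$, so it fixes the same point.
\end{proof}

\subsection*{Rank two ray manifolds}

\begin{theorem}\label{thm-main}
\thmmain
\end{theorem}

\begin{proof}
Take a totally real cubic field. Through the three real embeddings, its ring of integers is a lattice $\mathcal O\subset\R^3$. The totally positive units act on $\R^3$ by positive diagonal matrices of determinant $1$ that preserve $\mathcal O$. By Dirichlet's unit theorem, the logarithms of these matrices form a lattice $\Lambda$ in the plane $\mathfrak a$ of traceless diagonal matrices.

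The group $\Pi$ is finitely generated, so $\Hom(\Pi,\Q\Lambda)$ is dense in $\Hom(\Pi,\mathfrak a)$. We can therefore choose the classes \eqref{eq-theta} in such a way that $(\theta_1,\theta_2,\theta_3)$ takes its values in $\Q\Lambda$ for every $t$.

Proposition~\ref{prop-line} gives an action of $\Gamma$ on the coordinate $x$ with linear part $e^{\theta_1}$. By cyclic symmetry, it also gives actions on $y$ and $z$ with linear parts $e^{\theta_2}$ and $e^{\theta_3}$. Their product is a morphism $\rho_t\colon\Gamma\to\R^3\rtimes\SL_3(\R)$, and $\rho_t\to\rho_0$.

This family is admissible. For a $z$-line, let $x_t$ and $y_t$ be the fixed points of $\Delta$ in the first two actions, and take $w=(x-x_t,y-y_t)$ and $h=z$. Conditions (1) and (2) of definition~\ref{def-adm} follow from proposition~\ref{prop-line}, and condition (3) is lemma~\ref{lem-sign}. The other lines are treated cyclically.

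For small $t$, proposition~\ref{prop-double} gives an incomplete affine structure on the double of $P$. Its linear holonomy is a finitely generated subgroup of the diagonal group $\{\pm1\}^3\exp(\Q\Lambda)$. The image of this subgroup modulo $\exp(\Lambda)$ is a finitely generated abelian torsion group, hence is finite. So the double has a finite cover $M$ with linear holonomy in $\exp(\Lambda)$. This proves~(1).

The manifold $M$ has the same developing map $D$ as the double. Suppose that $D$ is a cover onto its image $\Omega$, and consider the coordinates $(w,h)$ of a $z$-line. The line $\ell=\{w=0\}$ consists of endpoints of incomplete geodesics. So it avoids $\Omega$, and so do its images under $\rho_t(\Gamma)$. Fix $g\in\Gamma$ such that $\rho_0(g)$ is the translation by $(28,0,0)$. For small $t$, the line $\rho_t(g)\ell$ is parallel to $\ell$ and distinct from it. It therefore meets $\{h=h_t,\ w\neq0\}\subset\Omega$, a contradiction.
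\end{proof}

\section{Incomplete manifolds with parallel volume}\label{sec-4}

\paragraph{Markus conjecture}
Higher ranks and dimensions are obtained by taking products.

\begin{corollary}\label{cor-markus}
\thmmarkus
\end{corollary}

\begin{proof}
Take $K$ trivial. Let $A$ be the group of positive diagonal matrices of determinant $1$ whose last $n-r-1$ entries equal $1$. It has dimension $r$. The product of the manifold of theorem~\ref{thm-main} with $\R^{n-3}/\Z^{n-3}$ has linear holonomy in $A$. Its developing map is $D\times\mathrm{id}$, which is not a cover onto its image.
\end{proof}

\paragraph{Flat metrics and complex structures}
We use the two classical torus bundles attached to a parallel lattice.

\begin{corollary}\label{cor-pseudo}
\thmpseudo
\end{corollary}

\begin{proof}
Let $M$ be given by theorem~\ref{thm-main}. The invariant lattice $\mathcal O$ and its dual $\mathcal O^*$ define parallel lattices in the fibers of $TM$ and $T^*M$. The quotients $TM/\mathcal O$ and $T^*M/\mathcal O^*$ are closed $6$-manifolds.

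The second one has affine charts in $\R^3\times(\R^3)^*$, with changes of charts of the form
\begin{equation}
(x,\xi)\mapsto\big(Bx+b,\ {}^tB^{-1}\xi+b'\big).
\end{equation}
They preserve the flat metric $\sum dx_i\,d\xi_i$, which has signature $(3,3)$. The zero section is a closed totally geodesic copy of $M$, so there is an incomplete geodesic. Products with flat tori give all signatures with $p,q\geq3$.

The first quotient has charts in $\R^3\oplus i\R^3=\mathbf C^3$. The changes of charts are complex affine, with linear part $B\in\SL_3(\R)$. It is incomplete for the same reason.
\end{proof}

\paragraph{The figure-eight knot}
Now let $P$ be the exterior of the figure-eight knot. We use two classical facts. First, the Wirtinger presentation~\cite{CF}, with every other generator inverted, is
\begin{equation}\label{eq-wirt}
\Gamma=\big\langle\,y_i,\ i\in\Z/4\Z\ \big|\ y_{i+1}y_{i-1}y_i=y_{i-1}\,\big\rangle.
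\end{equation}
Here $\mu=y_0$ is a meridian and $y_2y_1y_0y_3$ is the corresponding null-homologous longitude. Second, the orbifold $O$ with underlying space $S^3$ and cone angle $2\pi/3$ along this knot is Euclidean~\cite{Dunbar}.

The representations of $\Gamma$ in $\SL_3(\mathbf C)$ are described in~\cite{HMP}. We only need one real curve of them, together with translation parts, and we verify it directly.

\begin{theorem}\label{thm-eight}
\thmeight
\end{theorem}

\begin{proof}
For $\kappa$ close to $1$, put
\begin{equation}
R=\begin{pmatrix}0&0&-1\\1&0&-1\\0&1&-1\end{pmatrix},\quad
F=\begin{pmatrix}1&0&-1\\0&0&-\kappa^{-1}\\0&\kappa&1-\kappa-\kappa^{-1}\end{pmatrix},\quad
p=\begin{pmatrix}0\\2\\1-2\kappa\end{pmatrix}.
\end{equation}
We have $R^4=1$, $\det R=-1$ and $\det F=1$. The affine map $f(x)=p+F(x-p)$ fixes the line $\ell=p+\R e_1$ pointwise. Let $g=R^2fR$, and let $G$ be its linear part. A computation gives
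\begin{equation}\label{eq-g}
G=\begin{pmatrix}\kappa&1-\kappa&-1\\0&\kappa^{-1}&-\kappa^{-1}\\0&\kappa^{-1}-1&-\kappa^{-1}\end{pmatrix}=FGF,
\qquad g(p)=p-(2\kappa^2+\kappa+1)\,e_1.
\end{equation}
So $g$ preserves $\ell$. The maps $fgf$ and $g$ have the same linear part and agree at $p$, hence $fgf=g$.

Define $\rho^\kappa(y_i)=R^ifR^{-i}$. The word $y_1y_3y_0$ is sent to $Rfgf=Rg=\rho^\kappa(y_3)$. Conjugating by $R$ gives the other relations of \eqref{eq-wirt}. Thus $\rho^\kappa$ is a morphism $\Gamma\to\R^3\rtimes\SL_3(\R)$. It sends the meridian to $f$ and the longitude to $g^4$.

We identify $\rho^1$. At $\kappa=1$ all coefficients are integers, and $R$ and $F$ permute the four vectors $e_1,e_2,e_3,-e_1-e_2-e_3$. Moreover $f^3=1$, and $g^4$ is the translation by $-16e_1$. The image of $\rho^1$ is normalized by $R$, so it contains three independent translations. It is therefore a crystallographic group, and it is a quotient of the crystallographic group $\pi_1^{\rm orb}(O)=\Gamma/\langle\!\langle\mu^3\rangle\!\rangle$. Both groups are virtually $\Z^3$, so the kernel of this quotient map is finite. It is trivial, since a crystallographic group has no nontrivial finite normal subgroup. By Bieberbach's theorem, an isomorphism between crystallographic groups is an affine conjugation. We may thus take $\rho^1$ as the Euclidean holonomy $\rho_0$ of $P$.

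Since $g^4$ is a translation at $\kappa=1$, the lines of $\partial P$ parallel to the knot close up after one turn. The longitude is $\gamma\mu^j$ for some $j$, where $\gamma$ is the parallel. The linear part of $\rho^1$ is irreducible, so $g$, which normalizes its image and has determinant $-1$, is an isometry. It induces an isometry of $P$ that fixes $\gamma$ and reverses $\mu$. This isometry preserves the kernel of $H_1(\partial P)\to H_1(P)$, which is generated by the longitude. Hence $j=0$ and $\rho^\kappa(\gamma)=g^4$.

For $\kappa$ close to $1$, the plane $H=\operatorname{Im}(F-1)$ is a complement of $\R e_1$ that depends continuously on $\kappa$. At $\kappa=1$ it is orthogonal to $\ell$ for the Euclidean metric of $O$. It is preserved by $F$, and by $G$ since $GFG^{-1}=F^{-1}$. By the lower right block in \eqref{eq-g}, $G|_H$ has trace $0$ and determinant $-\kappa^{-1}$. So $G^4$ acts on $H$ as the scalar $\kappa^{-2}$.

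Take $p$ as the origin, $w$ along $H$ and $h$ along $\ell$. In these coordinates the family $\rho_t=\rho^{1+t}$ is admissible, and proposition~\ref{prop-double} applies.
\end{proof}

\paragraph{Open questions}
Together with~\cite{Carriere}, corollary~\ref{cor-pseudo} leaves one case undecided: is every closed flat manifold of signature $(2,q)$, $q\geq2$, complete? Our results also leave open the Kleinian form of the Markus conjecture, since the developing map in theorem~\ref{thm-main} is not a cover onto its image.

\end{document}
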